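\documentclass[10pt]{amsart}
\usepackage{amsthm,amsfonts,amsmath,amssymb}
\usepackage{hyperref}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\La}{\Lambda}
\newcommand{\la}{\lambda}
\newcommand{\dd}{\partial}
\newcommand{\sse}{\subseteq}
\newcommand{\lr}{\longrightarrow}
\newcommand{\wt}{\widetilde}
\newcommand{\Aug}{\operatorname{Aug}}
\newcommand{\Aut}{\operatorname{Aut}}
\newcommand{\St}{\operatorname{St}}
\newcommand{\GL}{\operatorname{GL}}
\newcommand{\SL}{\operatorname{SL}}
\newcommand{\Perf}{\operatorname{Perf}}
\newcommand{\bK}{\mathbf{K}}

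\begin{document}

\begin{abstract}
We determine which Lagrangian subvarieties of $(\C^*)^{2g}$ are augmentation varieties of Legendrian surfaces of genus $g$ in $\R^5$. They are exactly those which are defined over $\Q$ and on which the Steinberg symbol $\sum\{\la_i,\mu_i\}$ is torsion in $K_2$. The surfaces are built from planar graphs recording relations in the Steinberg group. We also prove a $Q$-deformation of the $K_2$ condition for the augmentation variety of every knot in $\R^3$.
\end{abstract}

\title{Augmentation varieties of Legendrian surfaces and $K_2$}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\section{Introduction}\label{sec:intro}

This article characterizes the Lagrangian varieties which are mirror to Legendrian surfaces. A closed connected Legendrian surface $\La\sse\R^5$ of genus $g$ with vanishing Maslov class has a dg-algebra over $\Z[H_1(\La)]$ \cite{EES}, whose augmentations sweep out a subvariety
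$$\Aug(\La)\sse H^1(\La;\C^*)\cong(\C^*)^{2g}.$$
In the program of \cite{AV,AENV} this variety is the mirror of $\La$, and its equations encode open Gromov--Witten invariants. For the surfaces associated to cubic planar graphs, the work of Casals--Murphy, Sackel and Treumann--Zaslow \cite{CM,Sa,TZ} describes it in terms of colorings of the faces by points of $\PP^1$. Further families are computed in \cite{CZ,DG,RS}. These results begin with a surface and produce a variety. Our goal is to decide, given a variety, whether there is a surface.

The first example suggests the answer. For the tetrahedral graph the variety is, up to signs, the curve $\la+\mu=1$, and this is the defining relation of the group
$$K_2(F)=F^*\otimes F^*/\langle a\otimes(1-a):a\neq0,1\rangle$$
of a field $F$. Write $\{a,b\}$ for the class of $a\otimes b$. A symplectic basis of $H_1(\La)$ gives coordinates $\la_1,\mu_1,\ldots,\la_g,\mu_g$ on $H^1(\La;\C^*)$. A closed subvariety $X\sse(\C^*)^{2g}$ is {\bf $K_2$-isotropic} if the symbol
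$$\sigma=\{\la_1,\mu_1\}+\ldots+\{\la_g,\mu_g\}$$
is torsion in $K_2(\C(X'))$ for every irreducible component $X'\sse X$. It is {\bf $K_2$-Lagrangian} if in addition all its components have dimension $g$. Our main result is that this condition and the field of definition are the only obstructions:

\begin{thm}\label{thm:main}
Let $g\geq1$.
\begin{itemize}
\item[(i)] The augmentation variety of every Legendrian surface $\La\sse\R^5$ of genus $g$ is defined over $\Q$ and $K_2$-isotropic. In particular, it has dimension at most $g$.
\item[(ii)] Let $X\sse(\C^*)^{2g}$ be a $K_2$-Lagrangian subvariety defined over $\Q$. Then $X=\Aug(\La)$ for some Legendrian surface $\La\sse\R^5$ of genus $g$, with a suitable symplectic basis and spin structure.
\end{itemize}
\end{thm}

Part (ii) prescribes the genus and the whole variety: there are no extra components. We do not classify the augmentation varieties which have components of dimension less than $g$. For tori, Theorem \ref{thm:main} determines all augmentation polynomials:

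\begin{cor}\label{cor:tori}
A curve $X\sse(\C^*)^2$ defined over $\Q$ is the augmentation variety of a Legendrian torus in $\R^5$ if and only if $\{\la,\mu\}$ is torsion on each of its components. In particular:
\begin{itemize}
\item[-] The $A$-polynomial of any compact $3$-manifold with torus boundary is the augmentation polynomial of a Legendrian torus in $\R^5$.
\item[-] The edge polynomials of the Newton polygon of an augmentation polynomial vanish only at roots of unity.
\item[-] The curve $\la+\la^{-1}+\mu+\mu^{-1}=5$, whose edge polynomials have that property, is not contained in the augmentation variety of any Legendrian torus in $\R^5$.
\end{itemize}
\end{cor}

The examples that motivate \cite{AV,AENV} are the conormal tori of knots. These lie in $S^*\R^3$ instead of $\R^5$, and their dg-algebras have a third parameter $Q$ coming from $H_2(S^*\R^3)$. The condition deforms with $Q$ as follows:

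\begin{thm}\label{thm:knots}
Let $(\la,\mu,Q)\in(\C^*)^3$ be the parameters of an augmentation of the knot contact homology of a knot in $\R^3$. Then
$$\{\la,\mu\}=\{Q,u\}\in K_2(\C)\quad\mbox{for some }u\in\C^*.$$
Consequently, for each fixed $Q$ the set of such $(\la,\mu)$ has dimension at most one. On a two-dimensional component of the augmentation variety on which $Q$ is not constant, the roots of the edge polynomials in $(\la,\mu)$ have the form $\zeta Q^r$, with $\zeta$ a root of unity and $r\in\Q$.
\end{thm}

The first consequence is the upper bound in the dimension count expected in \cite{Ng,AENV}. Conditions on edge polynomials like the second were tested on examples in \cite{FGS}.

The $K_2$ condition is well known in neighboring subjects. It holds for $A$-polynomials \cite{CCGLS}, and for moduli spaces of flat connections built from ideal triangulations \cite{DGG}, which include the chromatic varieties of cubic graphs. It is the quantizability criterion of \cite{GS}, and it is related to the integrality of BPS numbers in \cite{KoS}. Its infinitesimal form, isotropy for $\sum d\log\la_i\wedge d\log\mu_i$, belongs to the theory of relative Calabi--Yau structures \cite{BD}. To our knowledge, neither Theorem \ref{thm:main} nor Theorem \ref{thm:knots} was known.

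We prove Theorem \ref{thm:main} with constructible sheaves, quoting their correspondence with augmentations in Section \ref{sec:symbol}. Part (i) is proved in Section \ref{sec:vanishing}, by a version for families of Beilinson's $K$-theoretic index argument \cite{Be}. Part (ii) takes two steps. In Section \ref{sec:weaves} we turn a proof that $\sigma=0$ into a Legendrian weave \cite{CZ}; the passage from Steinberg relations to families of functions goes back to \cite{Vo,HW,Ig}, and related pictures are used for Legendrians in \cite{AGI}. In Section \ref{sec:removal} we remove the unwanted components by drawing von Staudt's constructions \cite{Mn} on the two halves of the front. Section \ref{sec:comp} proves Corollary \ref{cor:tori} and Theorem \ref{thm:knots}, the latter directly from the dg-algebra.

\section{The symbol of a Legendrian surface}\label{sec:symbol}

A {\bf Legendrian surface} is in this article a closed connected Legendrian submanifold $\La\sse J^1\R^2=\R^5$ with vanishing Maslov class. It is orientable, and we equip it with an orientation and a spin structure.

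\begin{definition}\label{def:aug}
Let $(\mathcal{A}_\La,\dd)$ be the $\Z$-graded Legendrian contact dg-algebra of $\La$ over $\Z[H_1(\La)]$. Denote by $Z(\La)\sse H^1(\La;\C^*)$ the set of restrictions to $H_1(\La)$ of dg-algebra maps $(\mathcal{A}_\La,\dd)\lr(\C,0)$. The {\bf augmentation variety} $\Aug(\La)$ is the Zariski closure of $Z(\La)$.\hfill$\Box$
\end{definition}

The set $Z(\La)$ is the image of a scheme of finite type over $\Z$, so it is constructible and invariant under $\Aut(\C)$. Changing the spin structure by a class in $H^1(\La;\pm1)$ translates $Z(\La)$ by that class \cite{EES}.

We use sheaves on $\R^2\times\R$ with singular support in $\La$, following the conventions of \cite{STZ}. Such a sheaf is locally constant away from the front. Crossing a sheet of the front upwards gives a map of stalks, whose cone is the {\bf microstalk}. Where two sheets cross, the four adjacent stalks form a bicartesian square. After a shift by the Maslov potential and a twist by the spin structure, the microstalks form a local system on $\La$ \cite{Gu}. A {\bf rank one sheaf} is a compactly supported sheaf with complex coefficients whose microstalks are one-dimensional. Its {\bf monodromy} is the resulting point of $H^1(\La;\C^*)$.

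\begin{thm}[\cite{EL,AE,GPS}]\label{thm:quoted}
Up to translation by a fixed element of $H^1(\La;\pm1)$, the set $Z(\La)$ is the set of monodromies of rank one sheaves on $\La$.
\end{thm}

Indeed, the dg-algebra with loop space coefficients is the endomorphism algebra of the linking disk of $\La$, as conjectured in \cite{EL} and proved in \cite[Theorems 1.1 and 1.2]{AE}. By \cite[Theorem 1.1]{GPS}, modules over this algebra are compactly supported sheaves, and the underlying complex of a module is the microstalk. We absorb the sign into the normalization of the monodromy.

The group $K_2$ of an algebraically closed field is uniquely divisible \cite{BT}. In particular $\{a,a\}=\{a,-1\}=0$ in $K_2(\C)$. Thus for a point $\xi\in H^1(\La;\C^*)$ the element $\sigma(\xi)\in K_2(\C)$ does not depend on the symplectic basis, and is unchanged by translations by $H^1(\La;\pm1)$. A complex point of a $\Q$-irreducible variety is {\bf generic} if its Zariski closure over $\Q$ is the whole variety.

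\begin{lemma}\label{lem:generic}
A subvariety $X\sse(\C^*)^{2g}$ defined over $\Q$ is $K_2$-isotropic if and only if $\sigma(\xi)=0$ for a generic point $\xi$ of each of its $\Q$-irreducible components. In that case $\dim X\leq g$.
\end{lemma}

\begin{proof}
Let $X'\sse X$ be an irreducible component over $\C$ and $F=\C(X')$. By unique divisibility and the transfer, an element of $K_2(F)$ is torsion if and only if it vanishes in $K_2(\overline F)$. An abstract isomorphism $\overline F\cong\C$ sends the coordinate functions to a generic point of the $\Q$-component containing $X'$, and any two generic points are conjugate under $\Aut(\C)$. This proves the equivalence. The homomorphism $\{a,b\}\mapsto d\log a\wedge d\log b$ shows that a $K_2$-isotropic variety is isotropic for a symplectic form, which bounds its dimension.
\end{proof}

A dense constructible subset defined over $\Q$ contains the generic points. Hence Theorem \ref{thm:main} follows from Lemma \ref{lem:generic} and parts (a) and (c) of the following statement.

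\begin{thm}\label{thm:precise}
Let $g\geq1$.
\begin{itemize}
\item[(a)] If $\La$ is a Legendrian surface and $\xi\in Z(\La)$, then $\sigma(\xi)=0$.
\item[(b)] If $\xi_1,\ldots,\xi_s\in(\C^*)^{2g}$ satisfy $\sigma(\xi_i)=0$, then there is a Legendrian surface $\La$ of genus $g$ with $\xi_1,\ldots,\xi_s\in Z(\La)$.
\item[(c)] If moreover the Zariski closure over $\Q$ of each $\xi_i$ has dimension $g$, then $\La$ can be chosen so that $\Aug(\La)$ is the union of these closures.
\end{itemize}
\end{thm}

Sections \ref{sec:vanishing}, \ref{sec:weaves} and \ref{sec:removal} prove (a), (b) and (c) respectively.

\section{Proof of $\sigma=0$}\label{sec:vanishing}

Let $\bK(k)$ denote the connective algebraic $K$-theory spectrum of a commutative ring $k$. A local system $\mathcal{E}$ of complex vector spaces on a closed oriented surface $S$ has a class $[\mathcal{E}]\in\bK(\C)^0(S)$. Rationally this class has a component in $H^2(S;K_2(\C)\otimes\Q)$, and we denote its value on $[S]$ by
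$$\langle\mathcal{E}\rangle\in K_2(\C)\otimes\Q=K_2(\C).$$
This element is additive in short exact sequences, and depends only on the image of $[S]$ in $H_2(\GL(\C);\Q)$. If $\mathcal{E}$ has rank one and monodromy $\xi$, then
\begin{equation}\label{eq:rankone}
\langle\mathcal{E}\rangle=\pm\sigma(\xi),
\end{equation}
with a universal sign. Indeed, $[S]$ maps to the sum of Pontryagin products $\sum\la_i\wedge\mu_i\in H_2(\C^*;\Q)$, the map $\Sigma^\infty B\C^*_+\to\bK(\C)$ is multiplicative, and the product $K_1\otimes K_1\to K_2$ is the Steinberg symbol up to sign \cite{Lo}. So Theorem \ref{thm:precise}.(a) is equivalent to the following proposition.

\begin{prop}\label{prop:index}
Let $\mathcal{L}$ be the local system of microstalks of a rank one sheaf on $\La$. Then $\langle\mathcal{L}\rangle=0$.
\end{prop}

The idea is that the $K$-theory class of a filtered complex is the sum of the classes of its graded pieces, and we use this over the base $\R^2$. After a small isotopy the front is generic, so the projection $\pi:\La\to\R^2$ has finite fibers.

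For $k=\Z$ or $\C$ and an open set $U\sse\R^2$, let $\mathcal{C}_k(U)$ be the stable category of sheaves of $k$-modules on $U\times\R$ with singular support in $\La$ and perfect stalks, which vanish below the front. Let $\mathcal{K}_k$ be the sheafification of the presheaf of spectra $U\mapsto\bK(\mathcal{C}_k(U))$. Taking the local system of microstalks, and taking the stalk above the front, we obtain maps of sheaves of $\bK(k)$-modules
$$\pi_*\underline{\bK(k)}_\La\stackrel{M}{\longleftarrow}\mathcal{K}_k\stackrel{T}{\lr}\underline{\bK(k)}_{\R^2},$$
where the underline denotes a constant sheaf. Both maps are compatible with $\Z\to\C$. We shall use two lemmas.

\begin{lemma}\label{lem:local}
The map $M$ is an equivalence.
\end{lemma}

\begin{proof}
It suffices to check this on stalks. Since $K$-theory commutes with filtered colimits, the stalk of $\mathcal{K}_k$ at $x$ is the $K$-theory of the category $\mathcal{C}_x$ of germs of sheaves along $\{x\}\times\R$. Let $z_1<\ldots<z_r$ be the heights of the points of the front over $x$, and choose $b_0<z_1<b_1<\ldots<z_r<b_r$. Given $\mathcal{F}\in\mathcal{C}_x$, let $\mathcal{F}_i$ be its pullback by $(x',z)\mapsto(x',\min(z,b_i))$. The upward maps give a natural filtration
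$$0=\mathcal{F}_0\lr\mathcal{F}_1\lr\ldots\lr\mathcal{F}_r=\mathcal{F}.$$
This defines a semiorthogonal decomposition of $\mathcal{C}_x$. Its $i$th piece consists of the germs at $y=(x,z_i)$ which vanish directly below $y$.

Every germ at $y$ is canonically an extension of such a germ by a constant sheaf. So this piece is the category of all germs at $y$ with singular support in $\La$, modulo constant sheaves. The microlocal cut-off lemma \cite{KS,Gu} says that, for a Legendrian with finite front projection, the microstalks identify this quotient with a product of copies of $\Perf(k)$, one for each point of $\La$ over $y$. By the additivity theorem \cite{Wa}, the microstalks induce an equivalence $\bK(\mathcal{C}_x)\simeq\bigoplus_{\pi^{-1}(x)}\bK(k)$.
\end{proof}

Set $\theta_k=T\circ M^{-1}$. It is a map of $\bK(k)$-modules, and $\theta_\C$ is obtained from $\theta_\Z$ by extension of scalars. Since $\pi$ is a proper map between oriented surfaces, there is also the trace map $\operatorname{tr}:\pi_*\underline{\Q}_\La\to\underline{\Q}_{\R^2}$. On compactly supported cohomology in degree two it is evaluation on $[\La]$.

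\begin{lemma}\label{lem:trace}
Rationally, $\theta_\C=\pm\operatorname{tr}\otimes\operatorname{id}_{\bK(\C)}$.
\end{lemma}

\begin{proof}
It is enough to prove this for $\theta_\Z$. We have $\pi_*=\pi_!$ and $\pi^!\underline\Q\simeq\underline\Q$. By adjunction, the rationalization of $\theta_\Z$ is the trace composed with multiplication by a class in
$$H^0(\La;K_0(\Z)\otimes\Q)\oplus H^1(\La;K_1(\Z)\otimes\Q)\oplus H^2(\La;K_2(\Z)\otimes\Q).$$
This group is $\Q$, because $K_1(\Z)$ and $K_2(\Z)$ have order two. To find the rational number, consider near a regular value of $\pi$ the constant sheaf $\Z$ on the region above one sheet. Its microstalk on that sheet and its stalk above the front both have Euler characteristic $\pm1$, and its other microstalks vanish. Hence the number is $\pm1$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:index}]
The sheaf $\mathcal{K}_\C$ is supported on the compact set $\pi(\La)$. A rank one sheaf $\mathcal{F}$ thus defines a compactly supported section $[\mathcal{F}]$ of it, with $M[\mathcal{F}]=\pm[\mathcal{L}]$. The restriction of $\mathcal{F}$ to a plane above the front is the zero object, so $T[\mathcal{F}]$ vanishes in $\bK(\C)^0_c(\R^2)=K_2(\C)$. By Lemma \ref{lem:trace}, $T[\mathcal{F}]=\pm\theta_\C[\mathcal{L}]=\pm\langle\mathcal{L}\rangle$.
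\end{proof}

\section{Weaves from Steinberg relations}\label{sec:weaves}

We recall the language of \cite{CZ}. A {\bf weave} is a Legendrian in $J^1\R^2$ whose front has three sheets, is horizontal outside a compact set, and has only transverse double curves, triple points and $D_4^-$ points as singularities. The singular set projects to a planar graph, possibly with closed edges. An edge has color $1$ if the two lower sheets cross over it, and color $2$ if the two upper sheets do. Triple points give hexavalent vertices. The $D_4^-$ points give monochromatic trivalent vertices, at which the projection to $\R^2$ is simply branched.

\begin{definition}\label{def:coloring}
A {\bf coloring} of a weave assigns to each face a flag $(p,m)$ in $\PP^2$, consisting of a point and a line through it. Across an edge of color $1$ the line is preserved and the point must change. Across an edge of color $2$ the point is preserved and the line must change.\hfill$\Box$
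\end{definition}

We regard $p$ and $m$ also as subspaces of $V=\C^3$. A coloring is the same as a sheaf with one-dimensional microstalks whose stalks, from bottom to top, are $0\sse p\sse m\sse V$ \cite{CZ}.

To obtain a closed surface, place three horizontal planes above the weave, and join them to its three sheets by nested cusp edges over the boundary of a large disk $\Omega$. We call the weave the {\bf floor}, the upper planes the {\bf ceiling}, and the result the {\bf closure} of the weave. The stalks of a rank one sheaf on the closure are, up to shift,
\begin{equation}\label{eq:stalks}
0\lr p\lr m\lr V\lr V/q\lr V/n\lr0.
\end{equation}
Such a sheaf amounts to a coloring of the floor and a flag $(q,n)$ which is opposite to the flag of the outer face.

Fix $g\geq1$ and set $N=2g+2$. All our floors agree over a disk $D$ with the following {\bf comb}. Place vertices $v_1,\ldots,v_N$ along the horizontal diameter of $D$, and draw a leg from each of them down to $\dd D$. The diameter and the legs have color $2$. They divide $D$ into an upper face $f_\infty$ and lower faces $f_0,\ldots,f_N$, and the edge $v_jv_{j+1}$ separates $f_\infty$ from $f_j$. Finally, draw inside $f_\infty$ a small theta graph of color $1$, that is, two vertices joined by three edges.

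Suppose that outside $D$ the three sheets are graphs of functions. Without the theta graph, the closure would consist of a sphere and a double cover of the sphere branched at $N$ points. The theta graph forms their connected sum. So the closure is a Legendrian surface of genus $g$, and its Maslov potential is constant on the floor.

Let $\gamma_j$ be the lift of $v_jv_{j+1}$, oriented from left to right on the middle sheet over $f_\infty$. Non-consecutive cycles $\gamma_j$ are disjoint. The number $\gamma_j\cdot\gamma_{j+1}=\pm1$ is independent of $j$, because the local picture is. Therefore, for the appropriate orientation of the surface, the classes
$$\gamma_2+\gamma_4+\ldots+\gamma_{2k},\qquad\gamma_{2k+1},\qquad k=1,\ldots,g,$$
form a symplectic basis. We use it to define $\la_k$ and $\mu_k$.

In any coloring, the lines $m_\infty,m_0,\ldots,m_N$ of the faces of the comb pass through a common point. Choose a coordinate $x$ on this pencil which sends $m_\infty$ to $\infty$ and $m_j$ to $x_j$, and set $t_j=x_j-x_{j-1}\neq0$. The monodromy along $\gamma_j$ is the cross ratio $\pm t_j/t_{j+1}$, with a sign independent of the coloring \cite{TZ,CZ}. We choose the spin structure so that
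\begin{equation}\label{eq:monodromy}
\la_k=\rho_2\rho_4\cdots\rho_{2k},\qquad\mu_k=\rho_{2k+1},\qquad\mbox{where }\rho_j=-t_j/t_{j+1}.
\end{equation}

Theorem \ref{thm:precise}.(b) is a consequence of the following proposition.

\begin{prop}\label{prop:exist}
Let $\xi_1,\ldots,\xi_s\in(\C^*)^{2g}$ satisfy $\sigma(\xi_i)=0$. Then the comb extends to a weave $\Gamma$, whose sheets are graphs outside $D$, and which for each $i$ has a coloring with monodromy $\xi_i$.
\end{prop}

Set $R=\C^s$, and regard the $\xi_i$ as a single point $(\la_k,\mu_k)\in(R^*)^{2g}$. The Steinberg group $\St_3(R)$ has generators $x_{ij}(a)$, for $i\neq j$ in $\{1,2,3\}$ and $a\in R$, and relations
$$x_{ij}(a)x_{ij}(b)=x_{ij}(a+b),\qquad[x_{ij}(a),x_{jk}(b)]=x_{ik}(ab)\quad(i\neq k),$$
$$[x_{ij}(a),x_{kl}(b)]=1\quad(j\neq k,\ i\neq l).$$
It is the product of $s$ copies of $\St_3(\C)$, and the kernel of $\St_3(\C)\to\SL_3(\C)$ is $K_2(\C)$ \cite{Ma,Mi}. It acts on the right on bases $(b_1,b_2,b_3)$ of $R^3$, with $x_{ij}(a)$ replacing $b_j$ by $b_j+ab_i$.

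Near $\dd D$ the sheets of the comb are the graphs of three functions $h_1,h_2,h_3$, where $h_3$ is the lowest. At a point where $h_i<h_j<h_k$, a basis determines the flag $(\langle b_i\rangle,\langle b_i,b_j\rangle)$. A {\bf loop of bases} consists of finitely many points on $\dd D$ and a basis on each complementary arc, such that at each point the basis changes by a generator $x_{ij}(a)$ for which $h_i<h_j$ at that point. Such a change preserves the flag. The product of these generators around $\dd D$ is the {\bf class} of the loop in $\St_3(R)$. We need two lemmas.

\begin{lemma}\label{lem:class}
There are $s$ colorings of the comb, with monodromies $\xi_1,\ldots,\xi_s$, whose flags along $\dd D$ are given by a loop of bases with class $\prod_k\{\la_k,\mu_k\}$.
\end{lemma}

\begin{proof}
Define units $s_0=s_1=s_N=1$, $s_{2k+1}=\la_k$ and $s_{2k}=\mu_k\mu_{k+1}\cdots\mu_g$, and set
$$\tau_j=(s_j/s_{j-1})^{(-1)^j},\qquad t_j=(-1)^{j+1}\tau_j,\qquad x_j=t_1+\ldots+t_j.$$
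Then $\rho_j=\tau_j/\tau_{j+1}$, so $\rho_{2k}=s_{2k+1}/s_{2k-1}$ and $\rho_{2k+1}=s_{2k}/s_{2k+2}$. Thus (\ref{eq:monodromy}) holds. Let $e_1,e_2,e_3$ be the standard basis, $u_\infty=e_2$ and $u_j=e_1+x_je_2$. Color the face $f_j$, including $j=\infty$, with the point $\langle e_3\rangle$ and the line $\langle e_3,u_j\rangle$. The two bounded faces of the theta graph receive the points $\langle e_2\rangle$ and $\langle e_2+e_3\rangle$.

Write $X=x_{12}$, $Y=x_{21}$ and $w(t)=Y(t)X(-t^{-1})Y(t)$. Define elements of $\St_3(R)$ by
$$W_0=1,\qquad W_j=w(-t_j)W_{j-1},\qquad B_j=Y(x_j)W_j.$$
The matrix of $W_j$ is monomial. Hence the columns of $B_j$ are $e_3$ and unit multiples of $u_j$ and $u_\infty$. Since $Y(t)w(-t)=X(t^{-1})Y(-t)$, we have
$$B_j=B_{j-1}\cdot\big(W_{j-1}^{-1}X(t_j^{-1})W_{j-1}\big)\cdot\big(W_{j-1}^{-1}Y(-t_j)W_{j-1}\big).$$
Each of the two conjugates is a single generator \cite[\S9]{Mi}. The first fixes the multiple of $u_{j-1}$, and turns the multiple of $u_\infty$ into one of $u_j$. The second fixes that vector, and turns the multiple of $u_{j-1}$ into one of $u_\infty$.

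Start with the basis $B_0$ at the left end of the diameter, and move along the lower half of $\dd D$. Apply the first generator in the face $f_{j-1}$ and the second in the face $f_j$. In both cases a multiple of the vector of the middle sheet is added to the vector of the top sheet, as required. We arrive at the right end of the diameter with the basis $B_N$.

It remains to compute $W_N$. Let $h(t)=w(t)w(1)^{-1}$. By \cite[\S9]{Mi} we have $w(-t)=w(t)^{-1}$ and $h(a)h(b)=\{a,b\}h(ab)$, where symbols are written multiplicatively. Since $\{a,a\}=1$ in $K_2(\C)$, also $h(a)^{-1}=h(a^{-1})$. Therefore
\begin{align*}
W_N&=w(\tau_N)w(\tau_{N-1})^{-1}\cdots w(\tau_2)w(\tau_1)^{-1}=h(s_N/s_{N-1})\cdots h(s_1/s_0)\\
&=\prod_{j=1}^N\{s_j,s_{j-1}\}=\prod_{k=1}^g\{s_{2k+1},s_{2k}/s_{2k+2}\}=\prod_{k=1}^g\{\la_k,\mu_k\}.
\end{align*}
In particular $W_N$ is central and its matrix is the identity. We close the loop along the upper half of $\dd D$ by applying $Y(-x_N)$, which is allowed in $f_\infty$. The class of the loop is $B_NY(-x_N)=W_N$.
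\end{proof}

\begin{lemma}\label{lem:picture}
If the class of a loop of bases is trivial, then $h_1,h_2,h_3$ extend to $\R^2\setminus D$, so that the result is a weave over which all $s$ colorings extend.
\end{lemma}

\begin{proof}
Let $D'=(\R^2\cup\{\infty\})\setminus\operatorname{Int}D$. A word which is trivial in a group given by a presentation bounds a van Kampen diagram. Dualizing it, we obtain a finite graph in the disk $D'$, missing $\infty$, which meets $\dd D$ at the marked points of the loop. Its edges, which we call walls, are cooriented and labelled by generators. The word around each interior vertex is a defining relation. The relations hold in $\SL_3(R)$, so the bases on $\dd D$ extend uniquely to the complementary regions, changing across each wall by its label.

We claim that the functions extend so that $h_i<h_j$ along every wall labelled $x_{ij}(a)$. At a vertex the required inequalities involve one pair $(i,j)$, or the three pairs $(i,j),(j,k),(i,k)$, or two pairs $(i,j),(k,l)$ with $(k,l)\neq(j,i)$. In each case they can be satisfied simultaneously. So the extension exists locally, and since the conditions are convex it exists globally by a partition of unity. We take the functions to be distinct constants near $\infty$. A small perturbation away from $\dd D$ and $\infty$ makes their graphs generic, and preserves the strict inequalities. These graphs extend the comb to a weave.

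At each point, the basis and the order of the $h_i$ determine a flag. It does not change across walls, so it is constant on the faces of the weave. Near an edge of the weave, the two flags are given by one basis and two orders which differ by an adjacent transposition. Hence the rules of Definition \ref{def:coloring} hold for each of the $s$ projections $R\to\C$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:exist}]
The class in Lemma \ref{lem:class} is $(\sigma(\xi_1),\ldots,\sigma(\xi_s))\in K_2(\C)^s$. It is trivial by hypothesis, so Lemma \ref{lem:picture} applies.
\end{proof}

\section{Removal of the other components}\label{sec:removal}

The weave $\Gamma$ of Proposition \ref{prop:exist} usually has many more colorings than the ones used to construct it. In this section we modify its closure so as to impose an arbitrary inequality on the monodromy.

\begin{prop}\label{prop:localize}
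Let $\La_0$ be the closure of $\Gamma$, and let $f\in\Z[\la_k^{\pm1},\mu_k^{\pm1}]$ be nonzero at $\xi_1,\ldots,\xi_s$. Then there is a Legendrian surface $\La$ of genus $g$ with
$$\{\xi_1,\ldots,\xi_s\}\sse Z(\La)\sse Z(\La_0)\cap\{f\neq0\}.$$
\end{prop}

\begin{proof}[Proof of Theorem \ref{thm:precise}.(c), assuming Proposition \ref{prop:localize}]
Let $X$ be the union of the closures over $\Q$ of the $\xi_i$. Then $X\sse\Aug(\La_0)$, and $\dim\Aug(\La_0)\leq g$ by part (a) and Lemma \ref{lem:generic}. So $X$ is a union of components of $\Aug(\La_0)$. The union $X'$ of the other components is defined over $\Q$ and contains no $\xi_i$. Choose $f$ with integer coefficients which vanishes on $X'$ and at none of the $\xi_i$. The resulting surface satisfies $Z(\La)\sse X$. It also satisfies $X\sse\Aug(\La)$, since $\Aug(\La)$ is defined over $\Q$ and contains the $\xi_i$.
\end{proof}

For Proposition \ref{prop:localize} we use two lemmas. The first is classical, and expresses the inequality in terms of points and lines.

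\begin{definition}\label{def:construction}
A {\bf construction} on given lines in $\PP^2$ is a finite list of instructions of three kinds: choose a free point, take the meet of two available lines, and take the join of two available points. A {\bf run} of the construction is a choice of the free points for which the two arguments of every meet and of every join are distinct.\hfill$\Box$
\end{definition}

\begin{lemma}\label{lem:staudt}
There is a construction with the following property. Let $m_\infty,m_0,\ldots,m_N$ be concurrent lines with $m_j\neq m_\infty$ and $m_j\neq m_{j-1}$, and define $\xi$ by (\ref{eq:monodromy}). Then the construction has a run on these lines if and only if $f(\xi)\neq0$.
\end{lemma}

\begin{proof}
Take the meet $p_0$ of $m_\infty$ and $m_0$, and choose three free points. Take the six joins of these four points, and all pairwise meets of the joins. This forces the four points to be a projective frame. Use it to define affine coordinates $(x,y)$ in which $p_0$ is the vertical point at infinity. Take the meet of each given line with the line at infinity, which forces the two to be distinct. The given lines are then $x=c_j$, for $j=\infty,0,\ldots,N$, and we can construct the points $(c_j,0)$. All these steps succeed for a general choice of the free points.

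Given $(a,0)$ and $(b,0)$, we construct $(a+b,0)$, $(a-b,0)$ and $(ab,0)$ as follows. The line through $(a,1)$ parallel to the join of $(0,1)$ and $(b,0)$ meets the $x$-axis at $(a+b,0)$. The line through $(a,1)$ parallel to the join of $(b,1)$ and $(0,0)$ meets it at $(a-b,0)$. The join of $(0,0)$ and $(1,a)$ meets $x=b$ at $(b,ab)$. Coordinates are transferred between the axes by horizontal lines, vertical lines and the diagonal. In all these steps the two arguments are distinct for every $a,b\in\C$.

Up to sign, each $\rho_j$ is a Laurent monomial in the nonzero differences $c_i-c_{i-1}$ and $c_i-c_\infty$. After multiplication by a product of such differences, $f(\xi)$ becomes an integer polynomial $F(c)$. Construct $(F(c),0)$, and end by taking its join with $(0,0)$.
\end{proof}

The incidences of a construction cannot in general be drawn in a single plane without crossings. We will record lines in the floor and points in the ceiling, which is now allowed to be a weave as well. We use two local modifications of the front.
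\begin{itemize}
\item[-] A {\bf circle} of color $c$ pushes two adjacent sheets of the floor, or of the ceiling, through each other over a disk contained in a face. It adds a closed edge of color $c$.
\item[-] A {\bf clasp} takes place over a small disk which lies in a face of the floor and in a face of the ceiling. A {\bf line clasp} pushes the top sheet of the floor up through the two lowest sheets of the ceiling. A {\bf point clasp} pushes the lowest sheet of the ceiling down through the two top sheets of the floor.
\end{itemize}
We make all crossings transverse. Then both modifications give embedded Legendrians, and they change neither the topology of the surface nor its Maslov potential.

Consider a rank one sheaf on such a surface, shifted so that the microstalks of the floor lie in degree zero. Let $\Omega^\circ$ be the complement in $\Omega$ of the clasp disks. Computing the stalks of the floor from below and those of the ceiling from above, we find that over $\Omega^\circ$ they have the form (\ref{eq:stalks}). Here $V$ is a local system of rank three on $\Omega^\circ$. The flags $(p,m)$ and $(q,n)$ are parallel on the faces of the floor and of the ceiling respectively, and obey the rules of Definition \ref{def:coloring} along the edges. The difficulty is that $V$ may have monodromy around the clasps.

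\begin{lemma}\label{lem:clasp}
Around a line clasp we have $n=m$, and the monodromy of $V$ is the identity on $m$ and on $V/m$. Around a point clasp we have $q=p$, and the monodromy of $V$ is the identity on $p$ and on $V/p$.

Conversely, colorings of the floor and the ceiling by flags in $\C^3$ define a rank one sheaf, provided that these equalities hold at the clasps and the two outer flags are opposite.
\end{lemma}

\begin{proof}
Consider a line clasp. The top sheet of the floor has microstalk $V/m$, which receives a map from the stalk directly above that sheet. When the sheet crosses another one, the bicartesian square identifies its microstalks on the two sides, compatibly with these maps. After the two crossings, the stalk above it is $V/n$. Hence $V\to V/m$ factors through $V/n$, that is, $n=m$. The region with stalk $m$ and the region with stalk $V/n$ both extend over the whole clasp disk, so these two local systems have trivial monodromy around it. The argument for a point clasp is dual.

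For the converse, the two colorings define subsheaves $\mathcal{F}$ and $\mathcal{G}$ of the constant sheaf $\C^3$ over $\Omega$. Their stalks increase through the flags $(p,m)$ and $(q,n)$ at the sheets of the floor and of the ceiling respectively. The equalities at the clasps ensure that $\mathcal{G}\sse\mathcal{F}$. The quotient $\mathcal{F}/\mathcal{G}$ has singular support in the floor and the ceiling, and one-dimensional microstalks. As the outer flags are opposite, near $\dd\Omega$ it is a direct sum of three sheaves, each constant between two sheets joined by a cusp edge. So it extends by zero across the cusps.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:localize}]
{\bf The surface.} Surround $\Gamma$ in the floor by three nested circles of colors $1,2,1$. The new outer face may then be colored with any flag opposite to the old outer flag. The ceiling initially has no edges.

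We now follow the construction of Lemma \ref{lem:staudt}, one instruction at a time. Each available line is {\bf stored} in a bounded face of the floor, beginning with the faces of the comb. Each available point is stored in a bounded face of the ceiling. We maintain the following property: the outer face of the ceiling overlaps every face storing a line, and the outer face of the floor overlaps every face storing a point. Nested circles are listed from the outside in.
\begin{itemize}
\item[-] For a free point, draw two small nested circles of colors $2,1$ in the outer face of the ceiling, over the outer face of the floor and away from the clasps. The inner face stores the point.
\item[-] For the meet of $\ell_1$ and $\ell_2$, choose an embedded arc in the outer face of the ceiling which misses the existing clasps. We require that it pass over the faces storing $\ell_1$ and $\ell_2$, and over the outer face of the floor. Draw four nested circles of colors $1,2,1,2$ closely around the arc. Place a line clasp between the second and third circles, over the face storing $\ell_1$. Then place a line clasp inside the fourth circle, over the face storing $\ell_2$. The innermost face stores the new point.
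\item[-] For a join, proceed in the same way with floor and ceiling exchanged, using the colors $2,1,2,1$ and point clasps.
\end{itemize}
The outer faces remain connected, so the arcs exist. If the circles are close enough to the arcs, the overlap property persists. Let $\La$ be the resulting surface. The modifications do not affect the floor near the cycles $\gamma_j$, so we can choose its spin structure so that (\ref{eq:monodromy}) holds.

{\bf The local system $V$ is trivial.} Fix a rank one sheaf on $\La$. We show that $V$ has no monodromy around any clasp, by descending induction on the order in which the clasps were introduced.

Consider a line clasp. It lies in a face of the ceiling which is immediately surrounded by a circle of color $2$, and then by a circle of color $1$. Let $\delta$ be a loop running just outside this pair of circles. It lies in a single face of the ceiling, with flag $(q_0,n_0)$, and it encloses the given clasp and otherwise only later ones. By induction $V$ extends over the later clasps. So the monodromy $A$ around our clasp is the monodromy along $\delta$, and therefore preserves $q_0$.

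Crossing the two circles inwards gives the flags $(q_1,n_0)$ and $(q_1,n)$, with $q_1\neq q_0$ and $n\neq n_0$. Thus $n\cap n_0=q_1$, and so $V=n\oplus q_0$. By Lemma \ref{lem:clasp}, $A$ is the identity on $n$ and on $V/n\cong q_0$. Hence $A=1$. The argument for a point clasp is dual.

{\bf The inclusion $Z(\La)\sse Z(\La_0)\cap\{f\neq0\}$.} Since $V$ is trivial, the sheaf gives colorings of the floor and of the ceiling by flags in a single $\PP^2$. The coloring of the floor restricts to a coloring of $\Gamma$. Thus the monodromy $\xi$, which is given by (\ref{eq:monodromy}), lies in $Z(\La_0)$.

Consider the four circles of a meet. By Lemma \ref{lem:clasp}, the flags inside the second, third and fourth circles have the form
$$(a,\ell_1),\qquad(b,\ell_1),\qquad(b,\ell_2).$$
The rule along the fourth circle gives $\ell_1\neq\ell_2$, and so the stored point $b$ is the meet of two distinct lines. Dually, each join stores the line through two distinct points. The stored elements therefore form a run, and $f(\xi)\neq0$ by Lemma \ref{lem:staudt}.

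{\bf The points $\xi_i$ lie in $Z(\La)$.} Take the coloring of $\Gamma$ with monodromy $\xi_i$, and a run on its lines, which exists by Lemma \ref{lem:staudt}. Choose the outer flags of the floor and of the ceiling in general position with respect to each other, to the old outer flag of $\Gamma$, and to all the points and lines of the run. Let $(q_0,n_0)$ be the outer flag of the ceiling. Inside the circles of a meet we use the flags
$$(a,n_0),\qquad(a,\ell_1),\qquad(b,\ell_1),\qquad(b,\ell_2),$$
where $a=\ell_1\cap n_0$ and $b=\ell_1\cap\ell_2$. They obey the rules because $q_0\notin\ell_1$, $b\notin n_0$ and $\ell_1\neq\ell_2$. Joins are colored dually. For a free point $b$ we use the flags $(q_0,\ell)$ and $(b,\ell)$, where $\ell$ is the line through $q_0$ and $b$. By Lemma \ref{lem:clasp} these colorings define a rank one sheaf, and its monodromy is $\xi_i$.
\end{proof}

\section{Computations}\label{sec:comp}

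We first recall from \cite{CCGLS} how $K_2$ constrains a Newton polygon. Let $X\sse(k^*)^2$ be an irreducible curve over an algebraically closed field $k$. A nonzero root $\rho$ of an edge polynomial of $X$ is the value of a monomial $\la^b\mu^{-a}$ at a place at infinity, where the orders of $\la$ and $\mu$ are a nonzero multiple of the primitive vector $(a,b)$. At any place above this one in a finite extension of $k(X)$, the tame symbol of $\{\la,\mu\}$ is
\begin{equation}\label{eq:tame}
\pm\rho^{e}\quad\mbox{for some integer }e\neq0.
\end{equation}

\subsection{Legendrian tori}

\begin{proof}[Proof of Corollary \ref{cor:tori}]
The first statement is the case $g=1$ of Theorem \ref{thm:main}. The $A$-polynomial has integer coefficients, and $\{\la,\mu\}$ is torsion on its components \cite{CCGLS}. This gives the first item. If $\{\la,\mu\}$ is torsion then so are its tame symbols, and the second item follows from (\ref{eq:tame}).

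For the third item, note that a curve contained in the augmentation variety of a torus is a union of its components, and hence is $K_2$-isotropic. The periods of the closed form
$$\eta(a,b)=\log|a|\,d\arg b-\log|b|\,d\arg a$$
depend only on $\{a,b\}$, because $\eta(a,1-a)$ is the differential of the Bloch--Wigner function. So they vanish when the symbol is torsion. The given curve contains the loop on which $\la=e^{i\phi}$ and $\mu>1$ is the real solution of $\mu+\mu^{-1}=5-2\cos\phi$. The period of $\eta(\la,\mu)$ along it is $-\int_0^{2\pi}\log\mu\,d\phi\neq0$.
\end{proof}

For example, the $A$-polynomial of the figure-eight knot shows that the curve
$$\la+\la^{-1}=\mu^4-\mu^2-2-\mu^{-2}+\mu^{-4}$$
is the entire augmentation variety of a Legendrian torus in $\R^5$.

\subsection{Knot conormals}

We use the formula of \cite{EENS}, in the conventions of \cite[Section 3]{Ng}, where $Q$ is denoted by $U$. Let the knot be the closure of a braid $\beta$ on $n$ strands. For complex numbers $a=(a_{ij})_{i\neq j}$, let $S(a)$ and $S'(a)$ be the upper and lower unitriangular matrices with these entries. Let $L_k(a)$ and $R_k(a)$ be the $n\times n$ matrices which differ from the identity by the blocks
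$$\begin{pmatrix}-a_{k+1,k}&1\\1&0\end{pmatrix}\qquad\mbox{and}\qquad\begin{pmatrix}-a_{k,k+1}&1\\1&0\end{pmatrix}$$
in rows and columns $k,k+1$. The $k$th braid generator acts by $a\mapsto a'$, where
\begin{equation}\label{eq:braid}
S(a')=L_k(a)S(a)R_k(a),\qquad S'(a')=L_k(a)S'(a)R_k(a).
\end{equation}
Composing along a word for $\beta$ gives a tuple $a^\beta$, and matrices $L_\beta$ and $R_\beta$ which relate $a$ to $a^\beta$ as in (\ref{eq:braid}). These are the values at $a$ of $\phi_\beta$, $\Phi^L_\beta$ and $\Phi^R_\beta$ in \cite{Ng}. An augmentation with parameters $(\la,\mu,Q)$ provides a tuple $a$ such that, with $S=S(a)$ and $S'=S'(a)$,
\begin{align}
S-\mu S'&=\Delta\big(S(a^\beta)-\mu S'(a^\beta)\big)\Delta^{-1},\label{eq:B}\\
QS-\mu S'&=\Delta L_\beta(S-\mu S').\label{eq:C}
\end{align}
Here $\Delta=\operatorname{diag}(\la\mu^wQ^c,1,\ldots,1)$, for integers $w$ and $c$ determined by $\beta$.

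\begin{proof}[Proof of Theorem \ref{thm:knots}]
Let $\mathcal{N}\sse\GL_n(\C)$ be the group of monomial matrices. It acts on the stable Steinberg group $\St(\C)$ by permuting and rescaling the generators. Set $\mathcal{H}=\St(\C)\rtimes\mathcal{N}$, with its natural map to $\GL(\C)$. The groups of upper and of lower unitriangular matrices lift canonically to $\St(\C)$ \cite[\S9]{Mi}, and we denote these lifts by a tilde.

First we lift (\ref{eq:braid}) to $\mathcal{H}$. Let $P\in\mathcal{N}$ be the transposition of $k$ and $k+1$, and set
\begin{align*}
\wt L_k&=x_{k,k+1}(-a_{k+1,k})P=Px_{k+1,k}(-a_{k+1,k}),\\
\wt R_k&=x_{k,k+1}(-a_{k,k+1})P=Px_{k+1,k}(-a_{k,k+1}).
\end{align*}
The element $\wt Sx_{k,k+1}(-a_{k,k+1})$ is the canonical lift of an upper unitriangular matrix with vanishing $(k,k+1)$ entry. Its conjugate by $P$ is then also such a lift. Hence $\wt L_k\wt S\wt R_k$ lies in the upper unitriangular subgroup of $\St(\C)$, and so equals $\wt S(a')$. The second expressions for $\wt L_k$ and $\wt R_k$ show in the same way that $\wt L_k\wt S'\wt R_k=\wt S'(a')$.

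Composing, we obtain lifts $\wt L_\beta,\wt R_\beta\in\mathcal{H}$, and the image of $\wt L_\beta$ in $\mathcal{N}$ is a permutation matrix $P_\beta$. Equation (\ref{eq:B}) holds separately above and below the diagonal, and therefore
$$\wt S=\Delta\wt L_\beta\wt S\wt R_\beta\Delta^{-1},\qquad\wt S'=\Delta\wt L_\beta\wt S'\wt R_\beta\Delta^{-1}.$$
Thus $\wt L=\Delta\wt L_\beta$ commutes with $\wt S'\wt S^{-1}$. The scalar matrix $\mu\in\mathcal{N}$ commutes with both of them, so $\wt L$ commutes with $\wt M=\mu\wt S'\wt S^{-1}$.

This pair defines a class in $H_2(\mathcal{H})$. Since $H_1$ and $H_2$ of $\St(\C)$ vanish \cite[\S5]{Mi}, the projection $H_2(\mathcal{H})\to H_2(\mathcal{N})$ is an isomorphism, inverse to the inclusion. Consequently, the commuting pairs of matrices
$$(L,M)=(\Delta L_\beta,\ \mu S'S^{-1})\qquad\mbox{and}\qquad(\Delta P_\beta,\ \mu)$$
define the same class in $H_2(\GL(\C))$. The corresponding local systems on the torus thus have the same invariant $\langle\cdot\rangle$ of Section \ref{sec:vanishing}. Triangularize each pair simultaneously, and let $(l_i,m_i)$ be the joint eigenvalues of $(L,M)$. Additivity and (\ref{eq:rankone}) give
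$$\sum_i\{l_i,m_i\}=\{\det(\Delta P_\beta),\mu\}=\{\la,\mu\}+c\{Q,\mu\}.$$

Multiplying (\ref{eq:C}) on the right by $S^{-1}$, we get $Q-M=L(1-M)$. Hence $Q-m_i=l_i(1-m_i)$. If $m_i=1$ then $\{l_i,m_i\}=0$. Otherwise $l_i=Q(1-m_i/Q)/(1-m_i)$, and the Steinberg relations for $m_i$ and for $m_i/Q$ yield
$$\{l_i,m_i\}=\{Q,m_i\}+\{1-m_i/Q,Q\}=\Big\{Q,\frac{m_i}{1-m_i/Q}\Big\}.$$
Summing over $i$ proves that $\{\la,\mu\}=\{Q,u\}$ for some $u\in\C^*$.

For a fixed $Q$, the set of pairs $(\la,\mu)$ is constructible and defined over $\Q(Q)$. If it were dense, it would contain a pair which is algebraically independent over $\Q(Q)$. For such a pair $d\log\la\wedge d\log\mu\neq0$ in $\Omega^2_{\C/\Q(Q)}$, whereas $\{Q,u\}$ maps to zero there. This is a contradiction.

Finally, consider a two-dimensional component on which $Q$ is not constant, and regard it as a curve over $\overline{\C(Q)}$. As in Lemma \ref{lem:generic}, the identity $\{\la,\mu\}=\{Q,u\}$ holds in the algebraic closure of the function field of each branch of this curve, and hence in a finite extension. The tame symbols of $\{Q,u\}$ are integer powers of $Q$. By (\ref{eq:tame}), each root $\rho$ of an edge polynomial satisfies $\rho^e=\pm Q^{e'}$ with $e\neq0$.
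\end{proof}

\end{document}
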